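\documentclass[11pt,oneside]{amsart}
\usepackage[margin=2.3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,thmtools,thm-restate,tikz-cd}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\one}{\mathbf 1}
\newcommand{\MGL}{\mathsf{MGL}}
\newcommand{\MZ}{\mathsf M\Z}
\newcommand{\cX}{\mathcal X}
\newcommand{\cF}{\mathcal F}
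\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Um}{Um}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}
\title[Projective Modules over the Real Spheres]{Unstable Motivic Homotopy Theory and Projective Modules over the Real Spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A_n=\R[x_0,\dots,x_n]/(x_0^2+\dots+x_n^2-1)$. We prove that, for all $n$ and $r$, the isomorphism classes of projective $A_n$-modules of rank $r$ correspond bijectively to those of real vector bundles of rank $r$ on $S^n$. This was known stably, and for $n\le 3$. We also prove that the elementary orbits of unimodular rows of length $r\ge3$ over $A_n$ correspond bijectively to the elements of $\pi_n(S^{r-1})$, unless $n=2r-2$. Both results come from a comparison of motivic and classical mapping spaces that needs no stable-range hypothesis. Over $\C$, the same comparison describes realization on the homotopy groups of spheres and Stiefel varieties beyond the Freudenthal range.
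\end{abstract}

\maketitle

\section{Introduction}

Let $n$ be a positive integer, and write
\[ A_n=\R[x_0,\dots,x_n]/(x_0^2+\dots+x_n^2-1),\qquad S^n_\R=\Spec A_n. \]
A finitely generated projective $A_n$-module $P$ determines a real vector bundle $|P|$ on the topological sphere $S^n$. The tangent bundle of $S^2$ arises in this way, and it supplies the standard example of a stably free module that is not free \cite{Swan62}. It is an old problem to decide which bundles arise, and whether $|P|$ determines $P$.

The stable form of the problem is solved. Fossum proved that $K_0(A_n)\to KO(S^n)$ is surjective \cite{Fossum}, and Swan proved that it is bijective \cite{Swan85}. In each fixed rank, modules and bundles correspond when $n=2$, by Barge and Ojanguren \cite{BO} (see also \cite{Swan93}), and when $n=3$, by Fasel \cite{FaselS3}. To our knowledge the problem has been open for every $n\ge4$.

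Gant and Williams \cite{GW} recently settled a different question about stably free modules by comparing motivic homotopy groups with classical ones. Their comparison holds in the range of the motivic Freudenthal theorem of \cite{ABH}, for maps out of the motivic spheres $S^{s,w}$ over an algebraically closed field. The problem above escapes both conditions. Modules of small rank lie far outside the stable range, and the motive of $S^n_\R$ involves the motives of anisotropic quadrics.

We prove four main theorems. The first solves the problem.

\begin{restatable}{theorem}{thmModules}\label{th:modules}
Let $n$ and $r$ be positive integers. The assignment $P\mapsto|P|$ is a bijection from the isomorphism classes of projective $A_n$-modules of rank $r$ to the isomorphism classes of real vector bundles of rank $r$ on $S^n$.
\end{restatable}

\begin{corollary}
A finitely generated projective $A_n$-module $P$ has a free summand of rank $t$ if and only if $|P|$ has $t$ everywhere independent continuous sections.
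\end{corollary}

The corollary follows by lifting a complementary bundle to a module. To give two further examples, every projective $A_n$-module of rank $2$ is free when $n\ge3$; and since $\pi_6(\SO(3))=\Z/12$, there are exactly twelve projective $A_7$-modules of rank $3$, all of them stably free.

The second theorem concerns the set $\Um_r(A_n)$ of unimodular rows of length $r$, on which the elementary group $E_r(A_n)$ acts. Such a row defines a continuous map $S^n\to\R^r\setminus\{0\}$.

\begin{restatable}{theorem}{thmRows}\label{th:rows}
Let $n\ge1$ and $r\ge3$. If $n\ne 2r-2$, then the map
\[ \Um_r(A_n)/E_r(A_n)\to\pi_n(S^{r-1}) \]
is bijective. If $n=2r-2$, then it is surjective and its source is uncountable.
\end{restatable}

Polynomial approximation does not give the surjectivity here, because the entries of a unimodular row can have no common \emph{complex} zero on the quadric.

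\begin{notation}
The ground field $k$ is $\R$ or $\C$. We write $|Y|$ for the realization of a motivic space $Y$, so that $|U|=U(k)$ for a smooth variety $U$. We write $S^{p,q}=S^{p-q}\wedge\Gm^{\wedge q}$, and $Y_\Q$ for the rationalization of a simply connected motivic space $Y$.
\end{notation}

Both theorems are deduced from the third. It applies to a class of simply connected motivic spaces that we call \emph{admissible} (Definition \ref{def:type}). The class contains $B\SL_r$, the spheres $S^{p,q}$ for $q+2\le p\le2q$, and the Stiefel varieties $V_r(\A^m)=\SL_m/\SL_{m-r}$ for $r\le m-2$.

\begin{restatable}{theorem}{thmComparison}\label{th:comparison}
Let $Y$ be an admissible motivic space over $k$. Let $X$ be one of the following:
\begin{enumerate}
\item $\Spec k$;
\item $S^n_\R$, where $k=\R$;
\item $S^{s,w}$, where $k=\C$ and $s\ge2w-2$.
\end{enumerate}
Then the following square of spaces is homotopy cartesian:
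\[\begin{tikzcd}[ampersand replacement=\&]
\Map(X,Y)\rar\dar\&\Map(|X|,|Y|)\dar\\
\Map(X,Y_\Q)\rar\&\Map(|X|,|Y_\Q|).
\end{tikzcd}\]
\end{restatable}

Thus the difference between the motivic and the classical mapping space is entirely rational. The fourth theorem records what this says over $\C$. In contrast with \cite{GW}, there is no upper bound on $s-w$.

\begin{restatable}{theorem}{thmComplex}\label{th:complex}
Let $Y$ be an admissible motivic space over $\C$, and suppose $w\ge0$ and $s\ge\max\{2w-2,w+2\}$. Then the realization map $\pi_{s,w}(Y)\to\pi_s(|Y|)$ has divisible kernel and torsion-free cokernel.
\end{restatable}

The proof of Theorem \ref{th:comparison} has three parts. First, the theorem holds for spaces whose weight is large compared with $\dim X$. This extends the method of Levine's comparison theorem \cite{Levine}. Second, up to an error of large weight, $Y$ is built by finitely many principal fibrations from infinite loop spaces of $\MGL$-modules, and the bidegrees of the cells of these modules can be controlled. Third, the algebraic cobordism of $X$ agrees with its topological counterpart in the bidegrees that occur. Over $\R$ this last part is a calculation with Rost motives. It would fail for motivic cohomology, but Milnor operations remove the offending classes on passing to $\MGL$.

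\begin{remark}
The idea of resolving a motivic space by infinite loop spaces of $\MGL$ is due to Hopkins, and it underlies the programme of Asok, Bachmann, Fasel and Hopkins on algebraizing vector bundles; see \cite{AF,ABHsurvey}. Statements like Theorem \ref{th:complex} and Corollary \ref{cor:Wood} belong to that programme, and we claim no priority for the complex case. A motivic form of the Ravenel--Wilson calculation appears in \cite[\S7]{BH}. We need only a coarse estimate on these loop spaces, which we prove directly in Proposition \ref{pr:Wilson}. Our main contribution is the real case, with Theorems \ref{th:modules} and \ref{th:rows}.
\end{remark}

\subsection{Outline}
Section \ref{sec:weights} collects estimates for weight and connectivity. Section \ref{sec:type} bounds the motives of infinite loop spaces. Section \ref{sec:stable} contains the stable comparison, including the calculation for real quadrics. Theorems \ref{th:comparison} and \ref{th:complex} are proved in Section \ref{sec:unstable}, and Theorems \ref{th:modules} and \ref{th:rows} in Section \ref{sec:modules}. A lemma on cell structures is deferred to Appendix \ref{sec:cells}.

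\subsection{Conventions}
We work with $\infty$-categories. We write $\Sigma^\infty\dashv\Omega^\infty$ for the adjunction between pointed motivic spaces and motivic $S^1$-spectra, and $\sigma\dashv\omega$ for the adjunction between $S^1$-spectra and $\PP^1$-spectra. The functor $\omega$ preserves colimits, and we abbreviate $\Omega^\infty\omega E$ to $\Omega^\infty E$. Mapping spectra are denoted by $\map$. An object is \emph{$c$-connective} if its homotopy sheaves vanish below degree $c$. We use the connectivity and Hurewicz theorems of \cite{Morel} freely.

Motives are identified with $\MZ$-modules, and $M(Y)$ and $\tilde M(Y)$ are the motive and reduced motive of $Y$. By \cite{Hoyois,Spitzweck}, we have $\MZ=\MGL/(x_1,x_2,\dots)$, where the $x_i$ generate the Lazard ring $\mathbb L$, and the $i$-th slice of $\MGL$ is $\mathbb L_i\otimes\Z(i)[2i]$.

\section{Weights and principal fibrations}\label{sec:weights}

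The estimates of this section are variations on those of \cite{ABH}.

\subsection{Weights}
An $S^1$- or $\PP^1$-spectrum has \emph{weight $\ge q$} if it lies in the localizing subcategory generated by the objects $\Gm^{\wedge q}\wedge U_+$, with $U$ smooth. A pointed space has weight $\ge q$ if its $S^1$-suspension spectrum does. We write $f_q$ for the cover of weight $\ge q$, and $s_q=f_q/f_{q+1}$ for the slice. On modules over $\MGL$ or $\MZ$, these functors agree with the analogous functors defined in the module category.

\begin{lemma}\label{lem:weights}
Let $q\ge0$ and $c$ be integers, and let $A$ be a $c$-connective $S^1$-spectrum of weight $\ge q$.
\begin{enumerate}
\item\label{i:fq} In either stable category, $f_q$ preserves $c$-connective objects. The $c$-connective objects of weight $\ge q$ are generated under colimits and extensions by the $S^c\wedge\Gm^{\wedge q}\wedge U_+$.
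\item\label{i:Fr} If $q\ge2$, the fibre of $A\to\omega\sigma A$ is $(c+1)$-connective and has weight $\ge2q$. In particular, $\omega$ preserves the property of having weight $\ge q$.
\item\label{i:Go} If $c\ge1$, the fibre of $\Sigma^\infty\Omega^\infty A\to A$ is $2c$-connective and has weight $\ge2q$. In particular, $\Omega^\infty A$ has weight $\ge q$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (\ref{i:fq}), take $c=0$. The listed objects generate a $t$-structure on the objects of weight $\ge q$. Let $E$ be connective, and let $T$ be the negative truncation of $f_qE$ for this $t$-structure. Let $L$ be $\Omega_{\Gm}^q$ or $\omega\Omega_{\Gm}^q$, as appropriate. This functor preserves connectivity, and $Lf_qE=LE$, so $LT$ is connective. By the definition of $T$, the homotopy of $LT$ lies in negative degrees. Hence $LT=0$, and so $T=0$.

For (\ref{i:Fr}), part (\ref{i:fq}) lets us take $c=0$ and $A=\Sigma^\infty Z$, where $Z=\Gm^{\wedge q}\wedge U_+$. Let $F_m$ be the fibre of the $\PP^1$-stabilization map of $S^m\wedge Z$. For $m\ge q$, \cite[Thm.~6.3.4]{ABH} says that $F_m$ is weakly $S^{m+3q-1,2q}$-cellular. Thus $\Sigma^\infty F_m$ is $(m+q-1)$-connective and has weight $\ge2q$. The fibre of $A\to\omega\sigma A$ is the colimit of the $\Sigma^{-m}\Sigma^\infty F_m$.

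For (\ref{i:Go}), apply the Goodwillie tower of $\Sigma^\infty\Omega^\infty$ \cite[\S6]{Kuhn} sectionwise to the connected cover of $A$, and localize. The layers are $(A^{\wedge i})_{h\Sigma_i}$, and the connectivity of the remainders tends to infinity. So the fibre $F$ in question is $2c$-connective, and it is an extension of an object of weight $\ge2q$ by an object of arbitrarily high connectivity. By (\ref{i:fq}), $F/f_{2q}F$ is infinitely connective, and so vanishes.
\end{proof}

\subsection{Towers}
Let $P'\to P\to B$ be a fibre sequence of pointed motivic spaces with $B$ connected, and put $G=\Omega B$. Then $P$ is the homotopy orbit space $P'_{hG}$. The bar construction gives $\Sigma^\infty(P/P')$ an exhaustive increasing filtration with layers
\begin{equation}\label{eq:bar}
\Sigma^\infty P'_+\wedge(\Sigma G)^{\wedge i},\qquad i\ge1.
\end{equation}

\begin{lemma}\label{lem:step}
Let $Y\to P$ be a map of simply connected pointed spaces of weight $\ge2$. Let $u\colon\Sigma^\infty(P/Y)\to A$ be a map between $c$-connective $S^1$-spectra of weight $\ge q$, where $c\ge3$ and $q\ge2$. Let $P'$ be the fibre of $P\to\Omega^\infty A$, with its canonical map from $Y$. Then $P'$ is simply connected and has weight $\ge2$, and there is a cofibre sequence
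\[ J\to\Sigma^\infty(P'/Y)\to\fib(u) \]
in which $J$ is $(c+1)$-connective and has weight $\ge q+2$.
\end{lemma}

\begin{proof}
Put $B=\Omega^\infty A$. The group $G=\Omega B$ is $(c-1)$-connective and has weight $\ge q$. With \eqref{eq:bar}, this gives the claims about $P'$. The map $u$ factors as
\[ \Sigma^\infty(P/Y)\to\Sigma^\infty(P/P')\to\Sigma^\infty B\to A, \]
and the first map has fibre $\Sigma^\infty(P'/Y)$. Comparing \eqref{eq:bar} with the bar filtration of $B$, we see that the fibre of the second has layers $\Sigma^\infty P'\wedge(\Sigma G)^{\wedge i}$ for $i\ge1$. Lemma \ref{lem:weights}(\ref{i:Go}) applies to the third. So the fibre of the composite of the last two maps is $(c+2)$-connective and has weight $\ge q+2$. Take $J$ to be its desuspension.
\end{proof}

Suppose $\Sigma^\infty(P/Y)$ is $3$-connective and has weight $\ge q\ge2$. Iterating the lemma with $u$ the identity gives a tower $\dots\to P_1\to P_0=P$ under $Y$, which we call the \emph{stabilization tower}. It has fibre sequences
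\begin{equation}\label{eq:tower}
P_{i+1}\to P_i\to\Omega^\infty C_i,\qquad C_i=\Sigma^\infty(P_i/Y),
\end{equation}
in which $C_i$ is $(3+i)$-connective and has weight $\ge q$. By the relative Hurewicz theorem, the connectivity of $Y\to P_i$ tends to infinity.

\section{The motives of infinite loop spaces}\label{sec:type}

\begin{definition}\label{def:type}
Let $a$ be an integer or $\infty$. An effective motive $M$ has \emph{type $\le a$} if, for every prime field $\F$ and every $q$, the motive $s_qM\otimes\F$ is a direct sum of motives $\F(q)[p]$ with $p\le2q+a$. The type of a space $Y$ is that of $M(Y)$. The type of an $\MGL$-module $N$ is that of $\MZ\wedge_{\MGL}N$.

A pointed motivic space is \emph{admissible} if it is simply connected, has weight $\ge2$, and has type $\le0$.
\end{definition}

The sums of shifts of $\F(q)$ form a subcategory of the motives with coefficients in $\F$ that is equivalent to the derived category of $\F$. So the motives of type $\le a$ are closed under extensions, retracts and filtered colimits, and types add under tensor product. If the condition is required only for one field $\F$ and for $q<m$, we speak of the type \emph{at $(\F,m)$}.

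\begin{lemma}\label{lem:type}
Let $P'\to P\to B$ be a fibre sequence in which $B$ is connected and $G=\Omega B$ has weight $\ge1$. Let $a\in\{0,\infty\}$. If $P$ has type $\le a$, and so does one of $B$ and $G$, then $P'$ has type $\le a$. The same holds at $(\F,m)$.
\end{lemma}

\begin{proof}
Put $\Lambda=M(G)$, an augmented algebra. For a $\Lambda$-module $L$, let $L_G=\Z\otimes_\Lambda L$, with the trivial action, and let $L'$ be the fibre of $L\to L_G$. If $L$ has weight $\ge q$, then $L'$ has weight $\ge q+1$, by the bar construction. Note that $M(P')_G=M(P)$.

Suppose $B$ has type $\le a$. Applying $(-)_G$ to $L\to L_G$ gives the split inclusion $L_G\to M(B)\otimes L_G$, so $(L')_G=\tilde M(B)[-1]\otimes L_G$. Iterating, we obtain a descending filtration of $M(P')$ whose $i$-th term has weight $\ge i$ and whose layers are $(\tilde M(B)[-1])^{\otimes i}\otimes M(P)$. These have type $\le a$.

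Suppose instead that $G$ has type $\le a$. If $L$ has weight $\ge q$, then $L\to L_G\to s_q(L_G)\simeq s_qL$ is a $\Lambda$-linear map to a trivial module. Starting from $L=\Lambda$, we see that the slice filtration of $\Lambda$ is a filtration by modules, with trivial action on the layers. Tensor it over $\Lambda$ with $M(P')$. The result is a descending filtration of $M(P')$ whose $q$-th term has weight $\ge q$ and whose layers are $M(P)\otimes s_q\Lambda$. These have type $\le a$.
\end{proof}

We can now justify the examples in the introduction. The spheres listed there are plainly admissible. The group $\SL_r$ has weight $\ge2$, by induction using \eqref{eq:bar} and $\SL_r/\SL_{r-1}\simeq S^{2r-1,r}$. Hence so does $B\SL_r$, whose motive is a sum of motives $\Z(q)[2q]$. Finally, $V_r(\A^m)$ is the fibre of $B\SL_{m-r}\to B\SL_m$, so \eqref{eq:bar} and Lemma \ref{lem:type} apply to it.

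\begin{proposition}\label{pr:Wilson}
Let $N$ be a $2$-connective $\MGL$-module of weight $\ge2$ and type $\le0$. Then $\Omega^\infty N$ has type $\le0$.
\end{proposition}

\begin{proof}
By \eqref{eq:bar} and Lemma \ref{lem:weights}, the motives of $\Omega^\infty N$ and $\Omega^\infty(N/f_mN)$ have the same slices $s_q$ for $q<m$. We use this without further comment. The first three steps treat $W=\Omega^\infty\Sigma^{2j,j}\MGL$, where $j\ge2$.

\emph{Step 1: $W$ has type $\le\infty$.} The slice tower of $\Sigma^{2j,j}\MGL$ gives a tower of principal fibrations whose groups are finite products of spaces $K(\Z(q),2q)$. In characteristic $0$, the motive of $K(\Z(q),2q)$ with coefficients in a field is a sum of Tate motives \cite[\S3]{VoEM}. Apply Lemma \ref{lem:type}.

\emph{Step 2: every map from a compact motive to $M(W)$ factors through the motive of a smooth scheme.} The space $W$ is a retract of $W'=\Omega^\infty(\MGL\wedge\PP^j_+)$. Let $\cF(S)$ be the groupoid of finite syntomic $S$-schemes equipped with a map to $\PP^j$. This is a commutative monoid under disjoint union, and $W'$ is its motivic group completion \cite[\S\S3.4, 4.1]{EHKSY}. Let $x\in\cF(k)$ be the class of a rational point of $\PP^j$. Following the method of \cite{BEHKSY}, we check that it is enough to invert $x$.

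Let $Z\in\cF(R)$, where $R$ is a local $k$-algebra. Since $Z$ is semilocal, its map to $\PP^j$ lands in a copy of $\A^j$ containing the chosen point. So we may take that map to be constant, up to $\A^1$-homotopy. Embed $Z$ in $\A^e_R$, with ideal $I$, and choose $g_1,\dots,g_e\in I$ giving a basis of $I/I^2$. For each coordinate $t_i$, the ideal $I^2$ contains monic polynomials in $t_i$ of every large degree. We may therefore assume that $g_i$ is $t_i^v$ plus terms of lower total degree. The zero scheme of the $g_i$ is then finite syntomic, and it contains $Z$ as an open and closed subscheme. The linear homotopy from $g_i$ to $(t_i-1)\cdots(t_i-v)$ deforms it, through finite syntomic schemes, to $v^ex$. Hence the motivic localization of $\cF[x^{-1}]$ is grouplike, and so it is $W'$.

It follows that $M(W')$ is the telescope of $x$ acting on $M(\cF)$. Spaces of embeddings in $\A^\infty$ are $\A^1$-contractible, so $\cF$ is motivically equivalent to the Hilbert scheme of finite local complete intersections in $\PP^j\times\A^\infty$; compare \cite[\S3.5]{EHKSY}. This is a filtered colimit of smooth schemes, and the claim follows.

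\emph{Step 3: $W$ has type $\le0$.} Work with coefficients in $\F$, and put $M=M(W)\otimes\F$. Suppose $q$ is least such that $s_qM$ has a summand $\F(q)[p]$ with $p>2q$. Recall that $H^{p',q'}$ vanishes on smooth schemes when $p'>2q'$. By the minimality of $q$, we have $\Hom(M/f_qM,\F(q)[p+1])=0$. So the projection $\alpha\colon f_qM\to\F(q)[p]$ extends to $M$. By Step 2, $\alpha$ vanishes on every compact motive mapping to $f_qM$. Write $f_qM$ as a filtered colimit of compact motives $T_i$ of weight $\ge q$. Then every map $s_qT_i\to\F(q)[p]$ induced by $\alpha$ is zero. But the inclusion of the compact summand $\F(q)[p]$ in $s_qM$ factors through some $s_qT_i$. This is a contradiction.

\emph{Step 4.} Apply Lemma \ref{lem:type} repeatedly to path fibrations. It shows that $\Omega^\infty\Sigma^{p,q}\MGL$ has type $\le0$ when $q+2\le p\le2q$. The same follows for sums of such modules, by taking finite products and filtered colimits.

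For general $N$, fix $(\F,m)$ and take the cofibre sequences $F_i\to N_i\to N_{i+1}$ of Lemma \ref{lem:cells}. All their terms are $2$-connective and have weight $\ge2$. We have just seen that $\Omega^\infty F_i$ has type $\le0$ at $(\F,m)$. The last space $\Omega^\infty N_e$ has the $\F$-motive of a point, since its stalks are $\F$-acyclic. Descending induction with Lemma \ref{lem:type} shows that $\Omega^\infty N_0$ has type $\le0$ at $(\F,m)$. Hence so does $\Omega^\infty N$.
\end{proof}

\section{The realization of spectra}\label{sec:stable}

In this section $X$ is as in Theorem \ref{th:comparison}, and $\ell$ is a prime. Choose $d\ge2$ such that $X$ is a finite colimit of smooth varieties of dimension $\le d$. Note that $|X|\to X(\C)$ is a homotopy equivalence in each case.

Realization extends to a colimit-preserving functor $A\mapsto|A|$ on $S^1$-spectra. Define $D(A)$ by the cofibre sequence
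\[ \map(X_+,A)\to\map(|X|_+,|A|)\to D(A). \]
The functor $D$ preserves colimits, and it lowers connectivity by a bounded amount. Our aim is to bound $D(A)/\ell$ from above.

\subsection{Rigidity}
Call $A$ \emph{rigid} if $A(\mathcal O^h_{U,x})\to A(k)$ is an equivalence for every smooth $U$ and every $x\in U(k)$. For every $\PP^1$-spectrum $E$, the spectrum $\omega E/\ell$ is rigid, by the rigidity theorem of \cite{AD}. The next lemma is a form of Suslin's argument in \cite{Suslin}.

\begin{lemma}\label{lem:rigid}
If $A$ is rigid, then the natural map $A(k)\to|A|$ is an equivalence. Consequently, any natural transformation $A(U)\to\map(|U|_+,A(k))$ that is the identity at $U=\Spec k$ agrees with realization.
\end{lemma}

\begin{proof}
Let $A'$ be the presheaf cofibre of $A(k)\to A$, and let $A''$ be its left Kan extension to $k$-analytic manifolds. A stalk of $A''$ is the value of the left Kan extension of $A'$ on a ring of convergent power series. By Popescu's theorem, this ring is a filtered colimit of smooth $k$-algebras. Being henselian, it is also the colimit of their henselizations at rational points. So the stalks of $A''$ vanish. For any spectrum $T$, the presheaf $\underline T\colon V\mapsto\map(V_+,T)$ on manifolds is a hypercomplete sheaf. Hence $\map(|A'|,T)=\map(A'',\underline T)=0$, which proves the first claim. A transformation as in the second claim is adjoint to a retraction $|A|\to A(k)$.
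\end{proof}

Put $\Gamma=\operatorname{Gal}(\C/k)$. A $\PP^1$-spectrum $E$ has a complex realization $E^{\mathrm{top}}$, which is a spectrum with $\Gamma$-action. The unit of the realization adjunction is a map $E\to E^B$ of $\PP^1$-spectra, where
\[ \map(U_+,E^B)=\map(U(\C)_+,E^{\mathrm{top}})^{h\Gamma}. \]
For $E=\MZ/\ell$ it is the comparison of motivic with \'etale cohomology; see \cite{HO}. Let $\Phi(U,E)$ be the cofibre of
\[ \map(U_+,E/\ell)\to\map(U_+,E^B/\ell). \]
If $E$ is an $\MGL$-module, then $\Phi(U,E)$ is an exact functor of the module $\MGL\wedge U_+$. We then allow any $\MGL$-module as the first argument.

Let $\rho\colon\one\to\Gm$ be the class of $-1$. Over $\C$ it is nilpotent. Over $\R$, real realization is an equivalence from $\rho$-periodic $\PP^1$-spectra to ordinary spectra \cite{Bachmann}.

\begin{lemma}\label{lem:DPhi}
Let $E$ be a $\PP^1$-spectrum. Then $D(\omega E[\rho^{-1}])=0$, and there is a cofibre sequence
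\[ D(\omega E)/\ell\to\Phi(X,E)\to\map(|X|_+,\Phi(\Spec k,E)). \]
\end{lemma}

\begin{proof}
For the first claim we may take $k=\R$. The presheaf $\omega E[\rho^{-1}]$ has the form $U\mapsto\map(|U|_+,T)$, so by Lemma \ref{lem:rigid} it suffices to see that it is rigid. Every \'etale neighbourhood $V$ of a real point has a refinement whose real points map into a contractible subset of $|V|$: adjoin the square root of a function that is positive only near the point. Rigidity follows.

For the second claim, apply Lemma \ref{lem:rigid} to $\omega E/\ell$ and $\omega E^B/\ell$. It identifies their realizations with their values on $\Spec k$. It also identifies the realization map for $\omega E^B/\ell$ with restriction along $|X|\to X(\C)$, which is an equivalence. The octahedral axiom now gives the sequence.
\end{proof}

\subsection{Spectra of large weight}
Let $\kappa$ be the cofibre of $\rho$ if $k=\R$, and let $\kappa=\one$ if $k=\C$. In both cases $\kappa^{\mathrm{top}}$ is a shift of $\Gamma_+$. So $\map(U_+,(E\wedge\kappa)^B)$ is a shift of $\map(U(\C)_+,E^{\mathrm{top}})$, and $\Phi(U,-\wedge\kappa)$ preserves colimits for every smooth variety $U$.

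We use Levine's slice convergence theorem in the form proved in \cite[\S5]{BEO}: over these fields, $\lim_m\map(\one,f_mE\wedge\kappa/\ell)=0$ whenever $E$ is bounded below. The same then holds with $U_+$ in place of $\one$. Indeed, if $U^\vee$ is the dual of $U_+$, then the towers $U^\vee\wedge f_mE$ and $f_m(U^\vee\wedge E)$ are interleaved, because $U_+$ has weight $\ge0$ and the weight of $U^\vee$ is bounded below.

\begin{proposition}\label{pr:high}\leavevmode
\begin{enumerate}
\item\label{i:highPhi} If $U$ is a smooth variety and $E$ has weight $\ge\dim U$, then $\Phi(U,E\wedge\kappa)=0$. If also $|U|$ is empty, then $\Phi(U,E)=0$.
\item\label{i:highD} If $A$ is a bounded-below $S^1$-spectrum of weight $\ge d$, then $D(A)/\ell=0$.
\end{enumerate}
\end{proposition}

\begin{proof}
First let $E=\Z(j)$, where $j\ge\dim U$. By the Beilinson--Lichtenbaum theorem \cite{Vo2,Vol}, $\Phi(U,E)$ is the Zariski hypercohomology of a complex whose cohomology sheaves are the $\mathcal H^i_{\text{\'et}}(\mu_\ell^{\otimes j})$ for $i>j$. These sheaves vanish over $\C$, and by a transfer argument they vanish over $\R$ if $\ell$ is odd. If $k=\R$ and $\ell=2$, the exact sequence of the extension $\C/\R$ shows that $\rho\colon\mathcal H^i\to\mathcal H^{i+1}$ is an isomorphism for $i>j$. In every case, $\Phi(U,E\wedge\kappa)=0$.

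Next let $V$ be smooth and projective of dimension $e$. Duality replaces the pair $(U,M(V)(j))$ by $(U\times V,\Z(j+e)[2e])$, so the vanishing holds for $E=M(V)(j)$. By taking colimits it holds for all motives of weight $\ge\dim U$.

To prove the vanishing in general, we may assume that $E$ is compact. Slices are $\MZ$-modules, so $\Phi(U,E\wedge\kappa)\simeq\lim_m\Phi(U,f_mE\wedge\kappa)$. The motivic terms have limit zero by slice convergence. So do the topological terms, since the connectivity of $(f_mE)^{\mathrm{top}}$ tends to infinity by Lemma \ref{lem:weights}(\ref{i:fq}). If $|U|$ is empty, then $\rho$ is nilpotent on the compact spectrum $U_+$, by \cite{Bachmann}. For large $i$, the map $\rho^i\colon\Phi(U,E)\to\Phi(U,E\wedge\Gm^{\wedge i})$ is then both null and an equivalence. This proves (\ref{i:highPhi}).

Now let $E$ have weight $\ge d$. Part (\ref{i:highPhi}) and Lemma \ref{lem:DPhi} show that $\rho$ induces equivalences
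\[ D(\omega E)/\ell\simeq D(\omega(E\wedge\Gm))/\ell\simeq\dots\simeq D(\omega E[\rho^{-1}])/\ell=0. \]
Thus $D(A)/\ell$ is unchanged when $A$ is replaced by the fibre of $A\to\omega\sigma A$. By Lemma \ref{lem:weights}(\ref{i:Fr}), repeating this makes $A$ arbitrarily connective. This proves (\ref{i:highD}).
\end{proof}

\subsection{Real quadrics}
A cohomology class of bidegree $(p,q)$ has \emph{Chow degree} $2q-p$ and lies on the \emph{diagonal} $p-q$. Define
\[ h(U,E)=\sup\{s:\pi_s\Phi(U,\Sigma^{2j,j}E)\ne0\text{ for some }j\in\Z\}. \]
This is the largest Chow degree in which $\Phi(U,E)$ has nonzero bigraded homotopy.

In this subsection $k=\R$ and $\ell=2$, and cohomology has coefficients in $\F_2$. We write $H_B^{**}$ for the theory represented by $\MZ^B/2$. On a point,
\[ H^{**}=\F_2[\tau,\rho]\subset H_B^{**}=\F_2[\tau^{\pm1},\rho]. \]
The monomial $\tau^{-a}\rho^e$ has Chow degree $e-2a$ and lies on the diagonal $a$.

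Let $m\ge1$ and $b=2^{m-1}-1$, and let $Z_m$ be the anisotropic real quadric of dimension $b$. The Rost motive $R_m$ of the symbol $\rho^m$ is a summand of $M(Z_m)$, and $R_1=M(\Spec\C)$. Every real quadratic form is excellent. So, by a theorem of Rost, the motive of every smooth projective real quadric is a sum of motives $\Z(i)[2i]$ and $R_m(i)[2i]$; see \cite[\S7]{KM}. Idempotents and isomorphisms of Chow motives lift to cobordism motives \cite[\S2]{VY}. We therefore regard $R_m$ as a summand of $\MGL\wedge Z_{m+}$, and these decompositions as decompositions of $\MGL$-modules.

Suppose $m\ge2$, and let $\cX$ be the \v Cech nerve of $Z_m$. We recall two facts from \cite[\S\S3--4]{Vo2}. First, there is a triangle of motives
\begin{equation}\label{eq:Rost}
M(\cX)(b)[2b]\to R_m\to M(\cX)\xrightarrow{\mu}M(\cX)(b)[2b+1].
\end{equation}
Second, the Milnor operations $Q_0,\dots,Q_{m-1}$ are exact on the reduced cohomology of the cofibre of $\cX_+\to S^0$. For $I\subseteq\{0,\dots,m-2\}$, put $Q_I=\prod_{i\in I}Q_i$. The next lemma is a case of a calculation of Orlov, Vishik and Voevodsky (see \cite{Yagita}). We include the argument.

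\begin{lemma}\label{lem:Cech}
There is a class $\gamma\in H^{m,m-1}(\cX)$ with image $\tau^{-1}\rho^m$ in $H_B^{**}(\cX)=H_B^{**}$. It satisfies $\mu=Q_0\cdots Q_{m-2}\gamma$, and
\[ H^{**}(\cX)=\F_2[\tau,\rho]\oplus\bigoplus_{i\ge0,\,I}\F_2[\rho]\,\mu^iQ_I\gamma. \]
\end{lemma}

\begin{proof}
Let $H_a$ be the diagonal $a$ of $H^{**}(\cX)$. By the Beilinson--Lichtenbaum theorem, $H_{\le0}=\F_2[\tau,\rho]$, and $H_1$ is the kernel of $H^*_{\text{\'et}}(\R)\to H^*_{\text{\'et}}(\R(Z_m))$. Since $\R(Z_m)$ has level $2^{m-1}$, this kernel is generated by $\rho^m$. So $H_1=\F_2[\rho]\gamma$.

The operation $Q_i$ raises the diagonal by $2^i$, and it is exact on $H_{>0}$ for $i\le m-2$. Hence $H_{>0}$ is free over the exterior algebra $\Lambda$ on $Q_0,\dots,Q_{m-2}$ \cite{AM}. In particular, its socle begins on the diagonal $b+1$.

The cohomology of $R_m$ vanishes on diagonals above $b=\dim Z_m$. By \eqref{eq:Rost}, $\mu\colon H_a\to H_{a+b+1}$ is surjective for $a=0$ and bijective for $a>0$. So the nonzero class $Q_0\cdots Q_{m-2}\gamma$ equals $\mu$, and multiplication by $\mu$ is $\Lambda$-linear by the Cartan formula. A $\Lambda$-generator on a diagonal $a$ with $2\le a\le b+1$ would give a nonzero socle element on the diagonal $a+b$, and hence one on the diagonal $a-1$. This is impossible. Thus $H_1\oplus\dots\oplus H_{b+1}=\Lambda\otimes H_1$, and multiplication by $\mu$ gives the rest.
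\end{proof}

\begin{proposition}\label{pr:Rost}
For every $m\ge2$, we have $h(R_m,\MGL)\le-1$.
\end{proposition}

\begin{proof}
We first compute the bigraded homotopy $\Psi$ of $\Phi(R_m,\MZ)$. Since $Z_m$ has no real points, $H_B^{p,*}(R_m)$ vanishes for large $p$. By \eqref{eq:Rost}, the image of $\mu$ in $H_B^{**}$ is nonzero, so it is $\tau^{-b-1}\rho^{2b+1}$. It follows that each class $\theta_I=Q_I(\tau^{-1})$ is nonzero. By its bidegree,
\[ \theta_I=\tau^{-a}\rho^{2a-2-|I|},\qquad\text{where } a=1+\sum_{i\in I}2^i. \]
It has Chow degree $-2-|I|$. As $I$ varies, $a$ takes each value in $\{1,\dots,b+1\}$ once.

Lemma \ref{lem:Cech} now identifies $H^{**}(\cX)$ with a subring of $H_B^{**}$ spanned by monomials. Any monomial $\tau^{-a}\rho^e$ of this subring with $e\ge2b+1$ is divisible by $\mu$ in the subring. Indeed, if $a\le b+1$ the quotient lies in $\F_2[\tau,\rho]$, and otherwise the lemma displays the factor $\mu$. By \eqref{eq:Rost}, the comparison map
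\[ H^{**}(R_m)=H^{**}(\cX)/\mu\longrightarrow H^{**}_B(R_m)=\F_2[\tau^{\pm1},\rho]/(\rho^{2b+1}) \]
is therefore injective, with cokernel $\Psi$. A basis of $\Psi$ consists of the monomials $\tau^{-a}\rho^e$ with $a\ge1$ and $0\le e\le2b$, other than the $\rho^c\theta_I$ with $c\ge m$.

Let $F\subset\Psi$ be spanned by the $\rho^c\theta_I$ with $0\le c<m$. These all have $e\le2b$, so $F$ is a free $\Lambda$-submodule. The quotient $\Psi/F$ lies in Chow degrees $\le-3$. For if $a\le b+1$, a remaining monomial has a smaller power of $\rho$ than the corresponding $\theta_I$; and if $a\ge b+2$, then $e-2a\le-4$.

Consider the Koszul complex $\Psi[v_1,\dots,v_{m-2}]$, with differential $\sum v_iQ_i$ and with the $v_i$ in Chow degree $0$. The homology of its subcomplex $F[v_1,\dots,v_{m-2}]$ is spanned by those $\rho^c\theta_I$ in $F$ for which $I\supseteq\{1,\dots,m-2\}$. Their Chow degrees are at most
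\[ (m-1)-2-(m-2)=-1. \]
So the whole Koszul complex is exact in Chow degrees $\ge0$.

Finally we pass to $\MGL$. Choose the generators of $\mathbb L$ as in \cite[\S6]{Hoyois}, so that the Bockstein $\beta_i$ of $x_i$ on $\MZ/2$ satisfies $\beta_{2^i-1}=Q_i$. Fix $j$. By Proposition \ref{pr:high}(\ref{i:highPhi}), the functor $\Phi(R_m,\Sigma^{2j,j}-)$ vanishes on spectra of large weight. In particular it inverts $\MGL/(x_1,\dots,x_t)\to\MZ$ for large $t$. Filter $\MGL$ by the tensor product over $\MGL$ of its $x_i$-adic filtrations, for $i\le t$. The weights of the terms tend to infinity, so the induced filtration of $\Phi(R_m,\Sigma^{2j,j}\MGL)$ is finite. The $E_1$-page of its spectral sequence is the weight-$j$ part of $\Psi[x_1,\dots,x_t]$, with $d_1=\sum x_i\beta_i$. Filter this complex by the degree in the variables other than $v_i=x_{2^i-1}$ for $1\le i\le m-2$. The graded pieces are sums of copies of the Koszul complex above. Hence $E_2$ vanishes in Chow degrees $\ge0$.
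\end{proof}

\begin{remark}
The class $\tau^{-1}\rho^{m-1}\in\Psi$ has Chow degree $m-3$. So for $m\ge3$ the proposition is false with $\MZ$ in place of $\MGL$.
\end{remark}

\subsection{The stable comparison}
We return to general $k$ and $\ell$.

\begin{proposition}\label{pr:stable}
Let $N$ be a bounded-below $\MGL$-module of weight $\ge2$ and type $\le a$, where $a$ is an integer. Then $\pi_i(D(\omega N)/\ell)=0$ for all $i>a$.
\end{proposition}

\begin{proof}
By Proposition \ref{pr:high}(\ref{i:highD}) and Lemma \ref{lem:cells}, applied with $m=d$ and $\F=\F_\ell$, it suffices to prove that
\begin{equation}\label{eq:goal}
\pi_i(D(\omega\Sigma^{2j,j}\MGL)/\ell)=0\qquad\text{for all $i\ge1$ and all $j$.}
\end{equation}
The slices of $\MGL$ and Proposition \ref{pr:high}(\ref{i:highPhi}) give
\begin{equation}\label{eq:slices}
h(U,\MGL\wedge\kappa)\le h(U,\MZ\wedge\kappa).
\end{equation}

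Suppose $k=\C$. The comparison map for $\MZ/\ell$ on a point is $\F_\ell[\tau]\to\F_\ell[\tau^{\pm1}]$, so $h(\Spec\C,\MGL)\le-2$. The cell $S^{s,w}$ shifts this bound by $2w-s\le2$. So $h(X,\MGL)\le0$, and Lemma \ref{lem:DPhi} gives \eqref{eq:goal}.

Suppose $k=\R$. We claim that $h(Z,\MGL\wedge\kappa)\le0$ if $Z$ is a point or a smooth projective quadric. Smashing with $\kappa$ raises $h$ by at most $1$. If $\ell$ is odd, transfer from $\C$ gives $h(Z,\MZ)\le-2$, and \eqref{eq:slices} proves the claim. If $\ell=2$, we treat the summands of $\MGL\wedge Z_+$ separately. The summands $R_m$ with $m\ge2$ are covered by Proposition \ref{pr:Rost}, and $R_1$ by the complex case. For a point, $\rho$ is injective on $\F_2[\tau^{\pm1},\rho]/\F_2[\tau,\rho]$, and its cokernel is spanned by the negative powers of $\tau$. These have negative Chow degree, so \eqref{eq:slices} applies again.

The sphere $S^n_\R$ is the complement of a smooth quadric $Z$ in a smooth projective quadric $\bar X$. The Gysin sequence
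\[ \MGL\wedge(S^n_\R)_+\to\MGL\wedge\bar X_+\to\Sigma^{2,1}\MGL\wedge Z_+ \]
and the claim give $h(X,\MGL\wedge\kappa)\le1$. By Lemma \ref{lem:DPhi}, the homotopy of $D(\omega(\Sigma^{2j,j}\MGL\wedge\kappa))/\ell$ vanishes in degrees $\ge2$, for all $j$. Therefore
\[ \rho\colon\pi_i(D(\omega\Sigma^{2j,j}\MGL)/\ell)\to\pi_{i+1}(D(\omega\Sigma^{2j+2,j+1}\MGL)/\ell) \]
is injective for $i\ge1$. The colimit of these maps is zero, by the first claim of Lemma \ref{lem:DPhi}. This proves \eqref{eq:goal}.
\end{proof}

\section{The unstable comparison}\label{sec:unstable}

Realization of motivic spaces preserves colimits and finite products, and hence groups and homotopy orbits. It therefore preserves fibre sequences with connected base. It follows that it preserves the connectivity of pointed spaces, and that $|\Omega^\infty A|=\Omega^\infty|A|$ when $A$ is connective. Rationalization tensors the homotopy sheaves of a simply connected space with $\Q$, and so it preserves fibre sequences of such spaces \cite{AFH}.

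We can now prove the third main theorem.

\thmComparison*

\begin{proof}
For a simply connected pointed space $P$, let $\lambda_P$ be the map from $\Map(X,P)$ to the pullback of the other three corners of the square for $P$. Its source and target both preserve fibre sequences of simply connected spaces. So, given such a sequence $P'\to P\to B$, if $\lambda_P$ is an equivalence and $\lambda_B$ is an inclusion of path components, then $\lambda_{P'}$ is an equivalence.

If $B=\Omega^\infty A$, then $\lambda_B$ is $\Omega^\infty$ of a map of spectra with cofibre $\Sigma^{-1}D(A)\otimes\Q/\Z$. Hence $\lambda_B$ is an inclusion of path components provided that
\begin{equation}\label{eq:mono}
\pi_i(D(A)/\ell)=0\qquad\text{for all $i\ge2$ and all primes $\ell$.}
\end{equation}

We construct, for each $q\ge2$, a map $Y\to P$ with the following properties:
\begin{itemize}
\item $P$ is admissible, and $\lambda_P$ is an equivalence;
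\item $C=\Sigma^\infty(P/Y)$ is $3$-connective and has weight $\ge q$.
\end{itemize}
For $q=2$, take $P$ to be a point. Given $P$ for some $q$, put
\[ N=\MGL\wedge\sigma C,\qquad P'=\fib(P\to\Omega^\infty N). \]
The fibre of $\one\to\MGL$ is connective and has weight $\ge1$. With Lemma \ref{lem:weights}(\ref{i:Fr}), this shows that the fibre of $C\to\omega N$ is $3$-connective and has weight $\ge q+1$. By Lemma \ref{lem:step}, the same is true of $\Sigma^\infty(P'/Y)$, and $P'$ is simply connected and has weight $\ge2$.

Since $Y$ and $P$ have type $\le0$, the module $N$ has type $\le1$. This has two consequences. First, $\omega N$ satisfies \eqref{eq:mono} by Proposition \ref{pr:stable}, so $\lambda_{P'}$ is an equivalence. Second, the group $\Omega^\infty\Sigma^{-1}N$ has type $\le0$ by Proposition \ref{pr:Wilson}, so $P'$ has type $\le0$ by Lemma \ref{lem:type}. This completes the induction.

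Now take the map $Y\to P$ for $q=d$, and form its stabilization tower \eqref{eq:tower}. Each $C_i$ has weight $\ge d$, so it satisfies \eqref{eq:mono} by Proposition \ref{pr:high}(\ref{i:highD}). Hence every $\lambda_{P_i}$ is an equivalence. The connectivity of $Y\to P_i$ tends to infinity. The same then holds for the induced maps on all four corners of the square, because $X$ and $|X|$ have finite cohomological dimension. Therefore $\lambda_Y$ is an equivalence.
\end{proof}

\thmComplex*

\begin{proof}
Let $F$ be the fibre of $\Map_*(\Gm^{\wedge w},Y)\to\Omega^w|Y|$, and let $F'$ be the corresponding fibre for $Y_\Q$. Theorem \ref{th:comparison}, applied to $S^{s,w}$ and to its base point, gives a cartesian square of pointed mapping spaces. In particular $\pi_{s-w}F\cong\pi_{s-w}F'$. The latter is a rational vector space, so the kernel of realization is a quotient of a rational vector space.

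The square also shows that an element of $\pi_s(|Y|)$ lies in the image if and only if its rationalization lies in the image of $\pi_{s,w}(Y_\Q)$. That image is a rational subspace, so the cokernel is torsion-free.
\end{proof}

Wood asked whether all homotopy classes of maps between spheres have polynomial representatives on the complex quadrics $S^n_\C=\Spec(A_n\otimes\C)$; see \cite{Wood,ABHsurvey,FH}. Theorem \ref{th:complex} implies that they do.

\begin{corollary}\label{cor:Wood}
For $n,m\ge1$, every element of $\pi_n(S^m)$ is represented by a morphism $S^n_\C\to S^m_\C$.
\end{corollary}

\begin{proof}
We have $S^n_\C\simeq S^{n,\lceil n/2\rceil}$ \cite{ADF}, and every motivic homotopy class $S^n_\C\to S^m_\C$ is represented by a morphism \cite[\S4.2]{AHW}. The cases $n\le m$ and $m=1$ are elementary, so let $n>m\ge2$. If $m\ge4$, then $S^m_\C$ is admissible, and the cokernel of realization is torsion-free. It is also torsion, because $\pi_n(S^m)\otimes\Q$ is zero or spanned by the Whitehead square, which is the realization of the motivic Whitehead square. If $m=3$, apply the theorem to $\pi_{n+1,\lceil n/2\rceil}(B\SL_2)$. If $m=2$, compose with the polynomial Hopf map $S^3_\C\to S^2_\C$.
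\end{proof}

\section{Application to projective modules and unimodular rows}\label{sec:modules}

From now on $k=\R$ and $X=S^n_\R$. It remains to understand the lower row of the square in Theorem \ref{th:comparison}. Over $\R$, the spaces $Y_\Q$ we need are not in general products of spaces $K(\Q(j),p)$. The next proposition shows that the difference does not affect the comparison.

\begin{proposition}\label{pr:rational}
Let $Y$ be admissible, and let $K$ be a finite product of spaces $K(\Q(j),p)$ with $j\ge2$ and $p\ge j+2$. Suppose that $Y_\Q\to K$ is surjective on second homotopy sheaves and is an equivalence over $\C$. Then the following square is homotopy cartesian:
\[\begin{tikzcd}
\Map(X,Y)\rar\dar&\Map(S^n,|Y|)\dar\\
\Map(X,K)\rar&\Map(S^n,|K|).
\end{tikzcd}\]
\end{proposition}

\begin{proof}
Let $A$ be a rational, bounded-below $S^1$-spectrum of weight $\ge2$ that vanishes over $\C$. We claim that $D(A)=0$. The plus part of $\sigma A$ is a rational motive \cite[\S16.2]{CD} that vanishes over $\C$, so it is zero by transfer. On the minus part, $\rho$ is invertible. Hence $D(\omega\sigma A)=0$ by Lemma \ref{lem:DPhi}. The fibre of $A\to\omega\sigma A$ satisfies the same hypotheses as $A$ and is more connective, by Lemma \ref{lem:weights}(\ref{i:Fr}). The claim follows by iteration.

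Form the stabilization tower \eqref{eq:tower} of $Y_\Q\to K$. By induction, each $P_i$ is rational and each $C_i$ vanishes over $\C$. So $D(C_i)=0$, and the square of realization maps for $P_{i+1}\to P_i$ is cartesian. In the limit, so is the square for $Y_\Q\to K$. Paste it to the square of Theorem \ref{th:comparison}.
\end{proof}

For $j\ge2$, let $\varphi^{p,j}$ denote the realization map from $H^p(X,\Q(j))$ to $\pi_0\map(S^n_+,|\omega\Q(j)[p]|)$.

\begin{lemma}\label{lem:cycle}
The map $\varphi^{2j,j}$ is bijective, and $\varphi^{2j-1,j}$ is surjective. If $n\ne2j-2$, then $\varphi^{2j-1,j}$ is bijective and $\varphi^{2j-2,j}$ is surjective. If $n=2j-2$, then the kernel of $\varphi^{2j-1,j}$ is uncountable.
\end{lemma}

\begin{proof}
We first identify the target. The cycle class map, followed by restriction to real points, is adjoint to a map
\[ t_j\colon|\omega\Q(j)[2j]|\to(\Q(j)[2j]^{\mathrm{top}})^{h\Gamma}. \]
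The right-hand side is $\Q[2j]$ for even $j$ and zero for odd $j$. The Chern character identifies $\bigoplus_{j\ge2}\omega\Q(j)[2j]$ with the rationalized $2$-connective cover of algebraic $K$-theory. The infinite loop space of that cover is $B\SL$, and $|B\SL|=B\SO$. On homotopy groups, $\bigoplus t_j$ is therefore the Pontryagin character on $\pi_*(B\SO)\otimes\Q$, which is an isomorphism. So each $t_j$ is an equivalence.

Since $S^n\simeq X(\C)$, it follows that $\varphi^{p,j}$ is the $\Gamma$-invariant part of the cycle class map of $X_\C\simeq S^{n,w}$, where $w=\lceil n/2\rceil$. For $p>0$ this map has the form
\[ H^p(\C,\Q(j))\oplus H^{p-n}(\C,\Q(j-w))\to H^p(S^n,\Q). \]
Its target vanishes unless $p=n$. If $p\in\{2j-1,2j\}$, the first summand vanishes, and the second vanishes except in two cases. If $p=n$, it is $H^0(\C,\Q(0))$, and the map is an isomorphism. If $p=2j-1$ and $n=2j-2$, it is $\C^\times\otimes\Q$, on which both eigenspaces of conjugation are uncountable. All the claims follow.
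\end{proof}

Over $\C$, the fundamental class $\A^r\setminus0\to K(\Z(r),2r-1)$ is a rational equivalence, and so is the map $B\SL_r\to\prod_{j=2}^rK(\Z(j),2j)$ given by the Chern classes \cite[\S5]{AFH}. With this we can prove the first two main theorems.

\thmModules*

\begin{proof}
The ring $A_1$ is a Dedekind domain whose class group has order $2$ and is generated by the M\"obius bundle. This settles $n=1$. For $n\ge2$, the ring $A_n$ is factorial \cite{Swan62} and every bundle on $S^n$ is orientable. This settles $r=1$, so let $n,r\ge2$.

Take $Y=B\SL_r$ and $K=\prod_{j=2}^rK(\Q(j),2j)$. On $B\SL_2$, the class $c_2$ induces the surjection $\mathbf K_2^{\mathrm{MW}}\to\mathbf K_2^{\mathrm M}$ of second homotopy sheaves. So Proposition \ref{pr:rational} applies to the Chern classes. The lower row of its square is an infinite loop map, and by Lemma \ref{lem:cycle} it is bijective on $\pi_0$ and surjective on $\pi_1$. Its fibres are thus nonempty and connected, and so are those of the upper row. Hence
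\[ [X,B\SL_r]\to[S^n,B\SO(r)] \]
is a bijection. By \cite[\S3.3]{AHW}, the source is the set of isomorphism classes of projective $A_n$-modules of rank $r$ with trivialized determinant.

Every bundle on $S^n$ can be oriented, so every bundle comes from a module. Suppose that $|P|\cong|P'|$. Trivialize the determinants of $P$ and $P'$. After changing the sign of one trivialization if necessary, the isomorphism of bundles preserves orientations. Therefore $P\cong P'$.
\end{proof}

\thmRows*

\begin{proof}
For $r\ge3$, the orbit set is $[X,\A^r\setminus0]$, by \cite[\S2]{FaselOrbits} and \cite[\S4.2]{AHW}. The space $Y=\A^r\setminus0\simeq S^{2r-1,r}$ is admissible, and $|Y|\simeq S^{r-1}$. Take $K=K(\Q(r),2r-1)$. The fundamental class induces $\mathbf K_r^{\mathrm{MW}}\to\mathbf K_r^{\mathrm M}$ on the lowest homotopy sheaves, so Proposition \ref{pr:rational} applies.

Use Lemma \ref{lem:cycle} with $j=r$. The fibres of $\Map(X,Y)\to\Map(S^n,S^{r-1})$ are nonempty in all cases, and they are connected if $n\ne2r-2$. If $n=2r-2$, they have uncountably many components. The fundamental groups of $\Map(S^n,S^{r-1})$ are countable, so in that case $\pi_0\Map(X,Y)$ is uncountable.
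\end{proof}

\appendix

\section{Cell structures on modules over algebraic cobordism}\label{sec:cells}

Fix a prime field $\F$ and an integer $m\ge2$, and write $\bar N=N/f_mN$. Call a spectrum \emph{$\F$-acyclic} if it vanishes modulo $\ell$, when $\F=\F_\ell$, or rationally, when $\F=\Q$. The following is the usual construction of cells from homology, ordered here by Chow degree.

\begin{lemma}\label{lem:cells}
Let $N$ be a $c$-connective $\MGL$-module of weight $\ge2$ and type $\le a$, where $a$ is an integer. There are cofibre sequences of $\MGL$-modules
\[ F_i\to N_i\to N_{i+1},\qquad0\le i<e, \]
such that $N_0=\bar N$, the module $N_e$ is $\F$-acyclic, and each $F_i$ is a sum of modules $\overline{\Sigma^{p,q}\MGL}$ with $2\le q<m$ and $q+c\le p\le2q+a$.
\end{lemma}

\begin{proof}
Put $M=\MZ\wedge_{\MGL}N$, and for $q<m$ let $C_q$ be the complex of abelian groups $R\Hom(\Z(q),s_qM)$. The map $C_q\otimes\Z(q)\to s_qM$ is an equivalence, since it becomes one after tensoring with any prime field. By Lemma \ref{lem:weights}(\ref{i:fq}) and the hypothesis on the type, the homology of $C_q$ lies in degrees $q+c$ to $2q+a$, and it is torsion-free in degree $2q+a$. Represent $C_q$ by a complex concentrated in these degrees, with free terms below degree $2q+a$ and a torsion-free term in that degree.

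The slice filtrations of $\MGL$ and of $M$ show that $\bar N$ has a finite filtration with layers
\begin{equation}\label{eq:layers}
\mathbb L_i\otimes C_q\otimes\Z(q+i)[2i],\qquad q+i<m.
\end{equation}
The layers with $i=0$ make up the quotient $\bar M$.

If all the $C_q$ are zero, then $\bar N=0$. Otherwise, let $s$ be least such that some term $C_{q,2q+s}$ is nonzero. Then all the layers \eqref{eq:layers} are built from motives $T\otimes\Z(q')[p']$ with $T$ torsion-free and $p'-2q'\ge s$. The group $\pi_{2q+s-1,q}$ of such a motive is zero for every $q$, because the motivic cohomology of a field vanishes in negative Chow degrees. So every element of $C_{q,2q+s}$, regarded as a map $\Z(q)[2q+s]\to s_qM$, lifts to $f_q\bar M$, and the resulting map to $\bar M$ lifts to a module map $\Sigma^{2q+s,q}\MGL\to\bar N$.

If $s<a$, lift a basis of each $C_{q,2q+s}$. This gives a map $F_0\to\bar N$. The complexes attached to its cofibre are the $C_q$ with their terms of degree $2q+s$ removed, so we may repeat the construction with a larger $s$. After finitely many steps either nothing remains or $s=a$. In the second case each $C_q$ is a torsion-free group in a single degree. Lift elements that form a basis of $C_q\otimes\F$. The complexes attached to the last cofibre are $\F$-acyclic, and by \eqref{eq:layers} so is the cofibre itself.
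\end{proof}

\end{document}
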